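\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[margin=2.5cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\spt}{\operatorname{spt}}

\title[Stable anisotropic minimal hypersurfaces]{Regularity and compactness of stable anisotropic minimal hypersurfaces without density bounds}
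\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a Schoen--Simon compactness theorem for every even elliptic integrand on a Riemannian manifold of any dimension $n+1\geq3$, assuming only a bound on area. A sequence of stable embedded anisotropic minimal hypersurfaces with bounded area subconverges, smoothly and with multiplicity, away from a closed set of vanishing $(n-2)$-dimensional measure. The hypersurfaces may be singular, and the limit belongs to the same class.

General integrands have no monotonicity formula, so an area bound gives no evident control on area ratios at small scales. Allard's 1983 estimate requires such control, and we show that it can be dispensed with. A De Giorgi iteration for the tilt function gives a sheeting theorem that involves only the area of the region of large tilt. A slicing argument bounds that area by the $L^2$ norm of the curvature, however many sheets are present. Together they give an $\eps$-regularity theorem with no hypothesis on area.
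\end{abstract}

\maketitle

\section{Introduction}

Let $M^{n+1}$, $n\geq 2$, be a Riemannian manifold without boundary, not necessarily complete. An \emph{elliptic integrand} on $M$ is a smooth positive function $F(x,p)$ of a nonzero tangent vector $p$ at $x$ such that $F(x,tp)=|t|F(x,p)$ for $t\neq0$ and $D_p^2F(x,p)$ is positive definite on $p^\perp$. A hypersurface $\Sigma$ with unit normal $\nu$ is \emph{$F$-minimal} if it is critical for
\[
\int_\Sigma F(x,\nu)\,d\Hc^n .
\]
This paper is about the regularity and compactness of stable $F$-minimal hypersurfaces.

For the area integrand the basic result is due to Schoen and Simon \cite{SS}: stable embedded minimal hypersurfaces with a small singular set form a compact class under area bounds. The monotonicity formula is used throughout their proof, since it turns an area bound into a bound on the ratios $r^{-n}\Hc^n(\Sigma\cap B_r(x))$ at all points and scales. Allard \cite{All74} showed that a formula of this kind essentially characterises the area integrand.

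For general $F$, minimisers have bounded area ratios by comparison, and they are smooth outside a closed $\Hc^{n-2}$-null set \cite{SSA}. For stable hypersurfaces, Allard \cite{All83} proved an estimate for the oscillation of the normal, with constants that depend on a bound for the area ratio. That dependence was the main obstacle in anisotropic min-max theory. De Philippis and De Rosa \cite{DD} worked around it in dimension three. De Philippis, De Rosa and Li \cite{DDL} then treated all dimensions, by proving a density bound for the particular hypersurfaces that their min-max construction produces. Other compactness results and curvature estimates concern surfaces in three-manifolds \cite{Whi}, or integrands close to area in low dimensions \cite{Win,CL}. To our knowledge, the Schoen--Simon theorem for a general integrand, under an area bound alone, has remained open for $n\geq3$. We prove it here.

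Our method comes from the paper of Bellettini, Li, Parise and Sarnataro \cite{BLPS} on the free-boundary problem, which builds on Bellettini's approach \cite{Bel} to the interior theory. There one keeps the variational problem in its exact form, derives a differential inequality for a tilt function on the hypersurface, tests stability with truncations of the tilt, and iterates in the manner of De Giorgi. The feature we exploit is that a truncated tilt vanishes on flat sheets, so the iteration never has to count them.

\subsection{Main result}
The second variation of an $F$-minimal hypersurface in the direction $f\nu$ is $Q_\Sigma(f)=-\int_\Sigma fLf$, where $L$ is the Jacobi operator (Lemma \ref{lem:jacobi}). As $F$ is even, $L$ does not depend on the sign of $\nu$, so $Q_\Sigma$ is defined whether or not $\Sigma$ is two-sided. We write $A$ for the second fundamental form.

\begin{definition}\label{def:class}
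The class $\Cc(F)$ consists of the smooth embedded hypersurfaces $\Sigma\subset M$, without boundary, that have the following properties. Here $S=\overline\Sigma\setminus\Sigma$.
\begin{enumerate}[(i)]
\item For every compact $K\subset M$, we have $\Hc^{n-2}(S\cap K)<\infty$ and $\int_{\Sigma\cap K}(1+|A|^2)<\infty$.
\item $\Sigma$ is $F$-minimal.
\item $Q_\Sigma(f)\geq0$ for every $f\in C^{0,1}_c(\Sigma)$.
\end{enumerate}
\end{definition}

For two-sided $\Sigma$, condition (iii) is the usual stability. Condition (i) is automatic when $S=\emptyset$, and it is only qualitative.

\begin{theorem}[Compactness]\label{thm:main}
Let $F_j$ and $F$ be elliptic integrands on $M$, with $F_j\to F$ locally smoothly. Let $\Sigma_j\in\Cc(F_j)$, and suppose that $\sup_j\Hc^n(\Sigma_j\cap K)<\infty$ for every compact $K\subset M$. Then there are a subsequence, a (possibly empty) hypersurface $\Sigma\in\Cc(F)$ and a locally constant function $\theta:\Sigma\to\{1,2,\dots\}$ with the following properties, where $S=\overline\Sigma\setminus\Sigma$.
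\begin{enumerate}[(a)]
\item $|\Sigma_j|\to\theta|\Sigma|$ as varifolds.
\item $\overline\Sigma_j\to\Sigma$ locally smoothly and graphically on $M\setminus S$, with multiplicity $\theta$.
\item $\Hc^{n-2}(S)=0$. In particular $S=\emptyset$ if $n=2$.
\end{enumerate}
\end{theorem}

\begin{remark}
Applied to a constant sequence, Theorem \ref{thm:main} says that the closure of every $\Sigma\in\Cc(F)$ is smooth outside a closed $\Hc^{n-2}$-null set. This is the conclusion of \cite{SSA} for minimisers. The codimension seven of \cite{SS} cannot be expected: the cone over the Clifford torus in $\R^4$ minimises a suitable elliptic integrand \cite{Mor}.
\end{remark}

Stability can be relaxed to a bound on the Morse index, as in \cite{Sha} for the area integrand.

\begin{corollary}[Bounded index]\label{cor:index}
Let $M$ be closed, and let $\Sigma_j$ be smooth closed embedded $F$-minimal hypersurfaces with bounded area and index at most $I$. Then a subsequence converges smoothly, with multiplicity, away from a closed set which is the union of an $\Hc^{n-2}$-null set and at most $I$ points.
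\end{corollary}

\subsection{Ideas of the proof}
The argument is local. We work in the unit ball $B_1\subset\R^{n+1}$, with $F$ in the class $\Fc(\Lambda)$ of integrands whose ellipticity and $C^4$ norm are controlled by $\Lambda$ (see Section \ref{sec:prelim}). For a unit vector $e$, the \emph{tilt function} is
\[
g_e=\sqrt{1-(\nu\cdot e)^2}.
\]
None of the constants below depends on the area of $\Sigma$.

\subsubsection{Sheeting near a hyperplane}
The first two results are anisotropic versions of theorems in \cite{Bel,BLPS}. We state them with a hypothesis on the region of large tilt only.

\begin{theorem}[$\eps$-regularity for the tilt]\label{thm:tilt}
There are $k_0\in(0,\frac1{20}]$ and $\eps_0>0$, depending only on $n$ and $\Lambda$, with the following property. Let $F\in\Fc(\Lambda)$, $\Sigma\in\Cc(F)$ and $0<k\leq k_0$. If
\begin{equation}\label{eq:small}
\Hc^n\big(\Sigma\cap\{g_e>k\}\big)\leq\eps_0k^n
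\end{equation}
for some unit vector $e$, then $g_e\leq2k$ on $\Sigma\cap B_{1/2}$.
\end{theorem}

\begin{theorem}[Sheeting]\label{thm:sheet}
Under the assumptions of Theorem \ref{thm:tilt}, $\overline\Sigma\cap B_{1/8}$ is the intersection of $B_{1/8}$ with finitely many disjoint smooth $F$-minimal graphs over a disc in $e^\perp$. Moreover $|A|\leq C(n,\Lambda)$ in $B_{1/8}$.
\end{theorem}

\subsubsection{From curvature to tilt}
To verify \eqref{eq:small}, one would normally blow up and study a tangent cone. Without density bounds a blow-up need not exist. We use the following inequality instead, which is the main new ingredient. It involves no equation.

\begin{proposition}\label{prop:slice}
For $k\in(0,1)$ put $\rho=k/200$. There are positive constants $\eps_1$ and $C_1$, depending only on $n$ and $k$, with the following property. Let $\Sigma\subset B_1$ be a smooth embedded hypersurface with $\Hc^{n-1}(B_1\cap\overline\Sigma\setminus\Sigma)=0$. Let $\theta:\Sigma\to\{1,2,\dots\}$ be locally constant, and put $\mu=\theta\,\Hc^n|_\Sigma$. If
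\[
\Ec:=\int|A|^2\,d\mu\leq\eps_1,
\]
then there is a unit vector $e$ such that $\mu(B_\rho\cap\{g_e>k\})\leq C_1\Ec$.
\end{proposition}

Embeddedness is essential, as two transversal hyperplanes show. The proof shows that any normal direction which carries a definite amount of area produces a nearly straight curve in most two-dimensional slices. Two different such directions would give curves that cross. Slicing by $2$-planes is also used in \cite{SS}, to exclude certain cones.

\begin{theorem}[$\eps$-regularity for the curvature]\label{thm:curv}
There are positive $\eps_2$ and $\rho_2$, depending only on $n$ and $\Lambda$, with the following property. If $F\in\Fc(\Lambda)$, $\Sigma\in\Cc(F)$ and $\int_\Sigma|A|^2\leq\eps_2$, then $\overline\Sigma\cap B_{\rho_2}$ is smooth and embedded, and $|A|\leq1/\rho_2$ there.
\end{theorem}

This gives an effective bound on the region of large curvature which is linear in the area.

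\begin{corollary}\label{cor:mink}
Let $F\in\Fc(\Lambda)$ and $\Sigma\in\Cc(F)$. For $0<r\leq\rho_2/4$, let $Z_r$ be the set of $x\in B_{1/2}$ such that $B_r(x)$ contains either a singular point of $\overline\Sigma$ or a point where $|A|>1/r$. Then
\[
\mathcal L^{n+1}(Z_r)\leq C(n,\Lambda)\,r^3\,\Hc^n(\Sigma).
\]
\end{corollary}

\subsubsection{From the sheeting theorem to compactness}
Stability bounds $\int|A|^2$ by the area. By Theorem \ref{thm:curv}, the convergence is then smooth outside a set $S$ of locally finite $\Hc^{n-2}$-measure. To show that $S$ is null, we apply Proposition \ref{prop:slice} a second time, now to the limit, whose curvature does not concentrate on $S$. Condition \eqref{eq:small} is stable under varifold convergence, so it passes back to the sequence.

\subsubsection{On the singular set}
All integrations by parts require $S$ to have zero $2$-capacity in $\Sigma$. The usual covering proof needs bounded area ratios. The authors of \cite{BLPS} avoid this with a Riesz potential that is superharmonic along every $n$-plane, a property tied to the area integrand. In Appendix \ref{app} we give an argument that works for any hypersurface with $|A|\in L^2$. It rests on the fact that the square root of a weighted count of the sheets over a hyperplane has finite Dirichlet energy.

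\subsection{Open questions and future directions}
Our proofs bypass upper density bounds and do not establish them.

\begin{question}
Does an area bound for $\Sigma\in\Cc(F)$ imply a bound for its area ratios at all smaller scales?
\end{question}

\begin{question}
Does $S$ always have dimension at most $n-3$? As far as we know, this is open even for minimisers.
\end{question}

\section{Preliminaries and Notation}\label{sec:prelim}

\subsection{Local setup}
In a chart with metric $\mathrm h$, the functional is the integral of $\sqrt{\det\mathrm h}\,F(x,\mathrm h^{-1}\nu)$ with respect to the Euclidean normal and the Euclidean area. This is again an elliptic integrand, and the class $\Cc(F)$ is unchanged. So we use Euclidean quantities from now on.

We denote by $\Fc(\Lambda)$ the set of elliptic integrands on $B_1$ such that
\[
\|F\|_{C^4(B_1\times\mathbb S^n)}\leq\Lambda,\qquad D^2_pF(x,\nu)\geq\Lambda^{-1}\ \text{ on }\nu^\perp\text{ for }|\nu|=1 .
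\]
If $B_r(x_0)\subset B_1$, then $F(x_0+rx,p)$ also belongs to $\Fc(\Lambda)$. Hence our local results apply, after rescaling, in every such ball. Closures are taken in $B_1$. Unless stated otherwise, $c$ and $C$ are positive constants that depend only on $n$ and $\Lambda$. We write $\nabla$ and $\dv$ for the tangential gradient and divergence on $\Sigma$, and we take $A=\nabla\nu$.

\subsection{The Jacobi operator}
Put $a=D_p^2F(x,\nu)$. Then $a\nu=0$, and $\Lambda^{-1}\leq a\leq C$ on $T\Sigma$. The first variation in the direction $f\nu$ is $\int_\Sigma H_Ff$, where
\begin{equation}\label{eq:HF}
H_F=\dv\big(D_pF(x,\nu)\big)+\nu\cdot D_xF(x,\nu)=\tr(aA)+\sum_{i=1}^{n+1}F_{x_ip_i}(x,\nu).
\end{equation}
The Jacobi operator is defined by letting $-Lf$ be the variation of $H_F$ in the direction $f\nu$.

\begin{lemma}\label{lem:jacobi}
Let $F\in\Fc(\Lambda)$ and let $\Sigma$ be $F$-minimal. Then $Lf=\dv(a\nabla f)+qf$ for a function $q$, and
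\begin{equation}\label{eq:jac}
|\tr(aA)|\leq C,\qquad |q-\tr(aA^2)|\leq C(1+|A|),\qquad |L(v\cdot\nu)|\leq C(1+|A|)
\end{equation}
for every constant unit vector $v$.
\end{lemma}

\begin{proof}
The first bound follows from \eqref{eq:HF}. Under the variation $f\nu$ we have $\delta x=f\nu$ and $\delta\nu=-\nabla f$, and for a vector field $Y$ along $\Sigma$,
\[
\delta(\dv Y)=\dv(\delta Y)-f\tr(A\nabla Y)+\langle\nabla_{\nabla f}Y,\nu\rangle .
\]
Take $Y=D_pF(x,\nu)$, and put $W=(\nu\cdot D_x)D_pF$. Then $\delta Y=-a\nabla f+fW$ and $\nabla Y=aA+O(1)$. By homogeneity, $\langle\nabla_{\nabla f}Y,\nu\rangle=\nabla f\cdot D_xF$. Also
\[
\delta(\nu\cdot D_xF)=-\nabla f\cdot D_xF-\nabla f\cdot W+O(1)f .
\]
When we add these, the first-order terms cancel, and we are left with
\[
\delta H_F=-\dv(a\nabla f)-\tr(aA^2)f+O(1+|A|)f .
\]
This gives the form of $L$ and the second bound.

Finally, translate $\Sigma$ by $tv$. The normal and the second fundamental form do not change at corresponding points. By the last expression in \eqref{eq:HF}, the $t$-derivative of $H_F$ is therefore $O(1+|A|)$. Since $H_F\equiv0$, the tangential part of $v$ does not contribute, and this derivative equals $-L(v\cdot\nu)$.
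\end{proof}

\subsection{Cutoff functions and the Sobolev inequality}
The next lemma is proved in Appendix \ref{app}.

\begin{lemma}\label{lem:cap}
Let $\Sigma\subset B_1$ be a smooth embedded hypersurface satisfying (i) of Definition \ref{def:class}, and let $K\subset B_1$ be compact. There are $\chi_i\in C^{0,1}_c(\Sigma)$ such that $0\leq\chi_i\leq1$, $\chi_i\to1$ a.e.\ on $\Sigma\cap K$, and $\int_{\Sigma\cap K}|\nabla\chi_i|^2\to0$.
\end{lemma}

Let $\Sigma\in\Cc(F)$ and $\varphi\in C^{0,1}_c(B_1)$. We test stability with $\varphi\chi_i$, use $q\geq c|A|^2-C$, and let $i\to\infty$. This gives
\begin{equation}\label{eq:L2}
\int_\Sigma|A|^2\varphi^2\leq C\int_\Sigma\big(|\nabla\varphi|^2+\varphi^2\big).
\end{equation}

The mean curvature of $\Sigma$ is at most $\sqrt n\,|A|$. So the Michael--Simon inequality \cite{MS}, applied to $f\chi_i$, gives
\begin{equation}\label{eq:MS}
\Big(\int_\Sigma f^{\frac n{n-1}}\Big)^{\frac{n-1}n}\leq C(n)\int_\Sigma\big(|\nabla f|+|A|f\big)
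\end{equation}
for every bounded, locally Lipschitz $f\geq0$ on $\Sigma$ that vanishes outside a compact subset of $B_1$. Stability will control the curvature term, so we do not need the anisotropic Michael--Simon inequality of Firester and Tsiamis \cite{FT}.

\section{Sheeting near a hyperplane}

Throughout this section $F\in\Fc(\Lambda)$ and $\Sigma\in\Cc(F)$. We fix $e$ and write $g=g_e$. This function is smooth where it is positive, and $|\nabla g|\leq|A|$.

\subsection{Differential inequality for the tilt}
For the area integrand, the following inequality goes back to Schoen; see \cite{SS,Bel}.

\begin{lemma}\label{lem:ineq}
There is $k_*=k_*(n,\Lambda)>0$ such that, for $0<k\leq k_*$,
\[
g\,L(g-k)\geq c|A|^2-C\qquad\text{on }\{g>k\}.
\]
\end{lemma}

\begin{proof}
Let $G(p)=|p-(p\cdot e)e|-k|p|$, so that $g-k=G(\nu)$. As $G$ is $1$-homogeneous, $G(\nu)=\sum_iG_{p_i}(\nu)\nu_i$. Hence
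\[
L\big(G(\nu)\big)=\sum_iG_{p_i}(\nu)\,L\nu_i+\tr\big(aA\,D^2G(\nu)A\big).
\]
On $T\Sigma$ we have $D^2G(\nu)=g^{-1}\Pi-k\,\mathrm{Id}$, where $\Pi$ is the orthogonal projection onto the $(n-1)$-dimensional space $\{e,\nu\}^\perp\subset T\Sigma$. Since $|DG|\leq2$ and $g\leq1$, \eqref{eq:jac} yields
\begin{equation}\label{eq:pre}
g\,L(g-k)\geq\Lambda^{-1}|A\Pi|^2-Ck|A|^2-C(1+|A|).
\end{equation}

Let $m$ be a unit tangent vector with $\Pi m=0$, and put $A'=A-\langle Am,m\rangle\,m\otimes m$. By symmetry of $A$, we have $|A'|^2\leq2|A\Pi|^2$. The remaining entry is controlled by the equation:
\[
\langle am,m\rangle\,|\langle Am,m\rangle|\leq|\tr(aA)|+|\tr(aA')|\leq C+C|A\Pi| .
\]
Thus $|A|^2\leq C(1+|A\Pi|^2)$. The claim follows from \eqref{eq:pre} and Young's inequality, once $k_*$ is small.
\end{proof}

\subsection{Caccioppoli-type inequality}

\begin{lemma}\label{lem:cacc}
For $0<k\leq k_*$ and $\varphi\in C^{0,1}_c(B_1)$,
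\[
\int_{\Sigma\cap\{g>k\}}\Big(1-\frac kg\Big)|A|^2\varphi^2\leq C\int_{\Sigma\cap\{g>k\}}\big(|\nabla\varphi|^2+\varphi^2\big).
\]
\end{lemma}

\begin{proof}
Suppose first that $\varphi\in C^{0,1}_c(\Sigma)$, and let $\psi=(g-k)_+$. We have
\[
\langle a\nabla(\psi\varphi),\nabla(\psi\varphi)\rangle=\psi^2\langle a\nabla\varphi,\nabla\varphi\rangle+\langle a\nabla\psi,\nabla(\psi\varphi^2)\rangle .
\]
Since $g$ is smooth near $\{g\geq k\}$, we can integrate the last term by parts. Stability then gives
\[
0\leq Q_\Sigma(\psi\varphi)=\int_\Sigma\psi^2\langle a\nabla\varphi,\nabla\varphi\rangle-\int_{\{g>k\}}\Big(1-\frac kg\Big)\,g\,L(g-k)\,\varphi^2 .
\]
The inequality now follows from Lemma \ref{lem:ineq} and $\psi\leq1$. For $\varphi\in C^{0,1}_c(B_1)$, apply it to $\varphi\chi_i$ and use Lemma \ref{lem:cap} and Fatou's lemma.
\end{proof}

\subsection{Proof of Theorem \ref{thm:tilt}}
Let $k_0=\min\{k_*/2,1/20\}$. For $\ell\geq0$ set
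\[
h_\ell=(2-2^{-\ell})k,\qquad r_\ell=\tfrac12+2^{-\ell-1},\qquad m_\ell=\Hc^n\big(\Sigma\cap B_{r_\ell}\cap\{g>h_\ell\}\big).
\]
Fix $\ell$. Let $h=(h_\ell+h_{\ell+1})/2$, $r=(r_\ell+r_{\ell+1})/2$ and $U=\Sigma\cap B_r\cap\{g>h\}$. On $U$ we have $1-h_\ell/g\geq2^{-\ell-3}$. Apply Lemma \ref{lem:cacc} at level $h_\ell$, with a cutoff that equals $1$ on $B_r$, is supported in $B_{r_\ell}$, and has gradient at most $C2^\ell$. This gives
\[
\int_U|A|^2\leq C8^\ell m_\ell .
\]

Next let $f=\beta(g)\varphi$, where $\beta$ and $\varphi$ take values in $[0,1]$ and are chosen as follows. The function $\beta$ vanishes below $h$, equals $1$ above $h_{\ell+1}$, and satisfies $|\beta'|\leq2^{\ell+2}/k$. The function $\varphi$ is supported in $B_r$, equals $1$ on $B_{r_{\ell+1}}$, and satisfies $|\nabla\varphi|\leq C2^\ell$. By \eqref{eq:MS} and the Cauchy--Schwarz inequality,
\[
m_{\ell+1}^{\frac{n-1}n}\leq\frac{C2^\ell}{k}\int_U(1+|A|)\leq\frac{C8^\ell}k\,m_\ell .
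\]
So $y_\ell=k^{-n}m_\ell$ satisfies $y_{\ell+1}\leq(C8^\ell y_\ell)^{n/(n-1)}$. This recurrence is superlinear, so $y_\ell\to0$ if $y_0\leq\eps_0(n,\Lambda)$. The relatively open set $\Sigma\cap B_{1/2}\cap\{g>2k\}$ then has measure zero, and hence it is empty. \qed

\subsection{Proof of Theorem \ref{thm:sheet}}
By Theorem \ref{thm:tilt}, $g\leq\frac1{10}$ on $\Sigma\cap B_{1/2}$, and we orient this set by $\nu\cdot e>0$. Write $x=(y,z)\in e^\perp\times\R$, and let $D_r$ be the disc of radius $r$ about the origin of $e^\perp$.

\emph{Step 1: A counting function.} Stokes' theorem and Lemma \ref{lem:cap} give
\[
\int_\Sigma(\nu_i\partial_l\varphi-\nu_l\partial_i\varphi)=0\qquad\text{for all }\varphi\in C^1_c(B_{1/2})\text{ and all }i,l.
\]
So the vector measure $\nu\,\Hc^n|_\Sigma$ is curl free in $B_{1/2}$, and it equals $Du$ for some $u\in BV_{\rm loc}(B_{1/2})$. The function $u$ is locally constant off $\overline\Sigma$ and jumps by exactly $1$ across $\Sigma$. As $B_{1/2}\setminus S$ is connected, we may assume that $u$ takes integer values.

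Let $E_i=\{u\geq i\}$, and let $\Gamma_i\subset\overline\Sigma$ be the support of $D\mathbf 1_{E_i}$ in $B_{1/2}$. Each point of $\Sigma\cap B_{1/2}$ lies on exactly one $\Gamma_i$, and near that point $\Gamma_i$ coincides with $\Sigma$.

\emph{Step 2: Lipschitz graphs.} The bound on $g$ shows that $v\cdot Du\geq0$ whenever $v=(v',1)$ with $|v'|\leq5$. So $u$ is nondecreasing in all these directions in the convex set $B_{1/2}$. Consequently, if $\Gamma_i$ meets $B_{1/8}$, then $\Gamma_i\cap(D_{1/4}\times(-\frac14,\frac14))$ is the graph of a $\frac15$-Lipschitz function $f_i:D_{1/4}\to(-\frac15,\frac15)$. These graphs are ordered and are disjoint outside $S$. Each has area at least $\Hc^n(D_{1/4})$, so there are finitely many. They cover $\Sigma\cap B_{1/8}$, and therefore also $\overline\Sigma\cap B_{1/8}$.

\emph{Step 3: Smoothness.} Each $f_i$ solves the Euler--Lagrange equation of
\[
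\int F\big((y,f),(-Df,1)\big)\,dy
\]
outside a relatively closed $\Hc^{n-1}$-null subset of $D_{1/4}$. Such a set can be cut off by functions whose gradients tend to zero in $L^1$. Since $Df_i$ is bounded, $f_i$ is a weak solution in all of $D_{1/4}$ (compare \cite[Appendix A]{BLPS}). The equation is uniformly elliptic on bounded gradients. By De Giorgi--Nash and Schauder theory, $f_i$ is smooth and $\|f_i\|_{C^2(D_{1/8})}\leq C$. The graphs are ordered and distinct, so they are disjoint by the strong maximum principle. \qed

\section{From curvature to tilt}

\subsection{Slices}
Let $\Sigma$, $\theta$, $\mu$, $\Ec$, $k$ and $\rho$ be as in Proposition \ref{prop:slice}. Put $S=\overline\Sigma\setminus\Sigma$ and $\sigma=k/100$. For unit vectors let $d(e,e')=\arccos|e\cdot e'|$ be the angle between the lines they span, so that $g_e\leq d(\nu,e)$.

Let $P$ be a $2$-plane through the origin, with orthogonal projection $\pi_P$. For $w\in P^\perp$ put
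\[
P_w=w+P,\qquad \gamma_w=\{x\in\Sigma\cap P_w:|\pi_P\nu(x)|>\tfrac12\}.
\]
The projection of $\Sigma$ to $P^\perp$ has Jacobian $|\pi_P\nu|$. So each $\gamma_w$ is a smooth $1$-manifold, and the coarea formula gives
\begin{equation}\label{eq:coarea}
\int_{P^\perp}\int_{\gamma_w}\theta|A|^2\,ds\,dw\leq\Ec .
\end{equation}
Since $\Hc^{n-1}(S)=0$ and $\dim P^\perp=n-1$, almost every $P_w$ is disjoint from $S$.

Let $e\in P$ be a unit vector, let $b\in\{1,2\}$, and let $x\in\Sigma\cap B_{5\rho}$ satisfy $d(\nu(x),e)<b\sigma$. We say that $x$ is \emph{$(e,b)$-straight in $P$} if the slice of $\Sigma$ through $x$ parallel to $P$ can be followed from $x$ for arclength $\frac12$, in both directions, inside $\Sigma\cap\{d(\nu,e)<(b+1)\sigma\}$. In that case the tangent to the resulting curve makes an angle less than $(b+1)\sigma$ with the line $P\cap e^\perp$. Indeed, the tangent is orthogonal to $\pi_P\nu$, and $\pi_P\nu$ is at least as close in angle to $\R e$ as $\nu$ is.

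\begin{lemma}\label{lem:straight}
Let $x\in P_w$ be as above, with $P_w\cap S=\emptyset$. If $x$ is not $(e,b)$-straight in $P$, then $\gamma_w$ contains an arc issuing from $x$, of length at most $\frac12$, on which $\int|A|^2\,ds\geq2\sigma^2$.
\end{lemma}

\begin{proof}
An arc of length at most $\frac12$ from $x$ stays in a fixed compact subset of $B_1$, and $\Sigma\cap P_w$ is closed in $B_1$. The slice is transversal as long as $d(\nu,e)\leq3\sigma$. So the only obstruction to continuing it is that $d(\nu,e)$ reaches $(b+1)\sigma$. In that case $\int|A|\,ds\geq\sigma$ along the arc, and the Cauchy--Schwarz inequality concludes the proof.
\end{proof}

\subsection{Heavy directions}
Fix $\delta=\delta(n)\in(0,1)$ with $\delta\,\omega_n2^n\leq\omega_{n-1}2^{-n-1}$, where $\omega_m$ is the volume of the unit ball of $\R^m$. For a unit vector $e$ put
\[
U_e=\Sigma\cap B_\rho\cap\{d(\nu,e)<\sigma\},\qquad U_e^*=\Sigma\cap B_{5\rho}\cap\{d(\nu,e)<2\sigma\}.
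\]
We call $e$ \emph{heavy} if $\mu(U_e)>\delta^{-1}\sigma^{-2}\Ec$. The next lemma says that the area of a heavy direction, however large, cannot lie over a small part of $e^\perp$.

\begin{lemma}\label{lem:heavy}
Let $e$ be heavy and let $P\ni e$ be a $2$-plane. The set of $w\in P^\perp\cap B_{\rho/2}$ with $P_w\cap U_e^*=\emptyset$ has at most a quarter of the measure of $P^\perp\cap B_{\rho/2}$.
\end{lemma}

\begin{proof}
For a unit vector $v\in e^\perp$, let $N_v$ be the set of $x\in U_e$ that are not $(e,1)$-straight in $\operatorname{span}\{e,v\}$. Straightness is an open condition on $(x,v)$, so there is no difficulty with measurability.

Fix $v$, and consider a slice $\gamma_w$ parallel to $\operatorname{span}\{e,v\}$ whose plane avoids $S$. By Lemma \ref{lem:straight}, for each $x\in N_v\cap\gamma_w$ the integral of $|A|^2$ over the points of $\gamma_w$ within intrinsic distance $\frac12$ of $x$ is at least $2\sigma^2$. We integrate this in $x$ with the weight $\theta$, which is constant on each component of $\gamma_w$. By Fubini's theorem,
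\[
2\sigma^2\int_{N_v\cap\gamma_w}\theta\,ds\leq\int_{\gamma_w}\theta|A|^2\,ds .
\]
The Jacobian exceeds $\frac12$ on $U_e$. So the coarea formula and \eqref{eq:coarea} give
\[
\mu(N_v)\leq\sigma^{-2}\Ec<\delta\,\mu(U_e).
\]
Averaging over $v$, we find a point $x\in U_e$ such that $x\in N_v$ only for a proportion less than $\delta$ of the unit vectors $v\in e^\perp$.

Let $\pi$ be the projection onto $e^\perp$. If $x\notin N_v$, the corresponding curve projects into the line $\pi(x)+\R v$ with speed at least $\frac12$. Its points within arclength $4\rho$ of $x$ belong to $U_e^*$. Hence $\pi(U_e^*)$ contains $\pi(x)+tv$ for all $|t|<2\rho$. The disc of radius $2\rho$ about $\pi(x)$ contains $e^\perp\cap B_\rho$. Using polar coordinates at $\pi(x)$, we conclude that
\begin{equation}\label{eq:cover}
\Hc^n\big((e^\perp\cap B_\rho)\setminus\pi(U_e^*)\big)\leq\delta\,\omega_n(2\rho)^n\leq\tfrac14\rho\cdot\omega_{n-1}(\rho/2)^{n-1}.
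\end{equation}

Now write the given plane as $P=\operatorname{span}\{e,v\}$, with $v\in e^\perp$ a unit vector. If $|w|<\rho/2$ and $P_w\cap U_e^*=\emptyset$, then the segment $\{w+tv:|t|<\rho/2\}$ lies in the set measured in \eqref{eq:cover}. This segment has length $\rho$, and the lemma follows from Fubini's theorem.
\end{proof}

\subsection{Proof of Proposition \ref{prop:slice}}
Let $\eps_1=\frac12\sigma^2\omega_{n-1}(\rho/2)^{n-1}$.

\emph{Step 1: Any two heavy directions satisfy $d(e,e')<k/2$.} Suppose not, and let $P=\operatorname{span}\{e,e'\}$. By \eqref{eq:coarea} and the choice of $\eps_1$, the set of $w$ with $\int_{\gamma_w}|A|^2\geq2\sigma^2$ has at most a quarter of the measure of $P^\perp\cap B_{\rho/2}$. Together with Lemma \ref{lem:heavy} for $e$ and for $e'$, this lets us choose $w$ such that
\[
P_w\cap S=\emptyset,\qquad\int_{\gamma_w}|A|^2\,ds<2\sigma^2,
\]
and $P_w$ contains points $x\in U_e^*$ and $x'\in U_{e'}^*$. By Lemma \ref{lem:straight}, $x$ is $(e,2)$-straight and $x'$ is $(e',2)$-straight in $P$.

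We thus have unit speed curves $\alpha,\beta:[-\frac12,\frac12]\to\Sigma\cap P_w$, along which $d(\nu,e)<3\sigma$ and $d(\nu,e')<3\sigma$ respectively. They satisfy
\[
|\alpha(s)-x-s\tau|\leq3\sigma|s|,\qquad|\beta(t)-x'-t\tau'|\leq3\sigma|t|,
\]
where $\tau$ and $\tau'$ are unit vectors spanning $P\cap e^\perp$ and $P\cap e'^\perp$. These two lines make the angle $d(e,e')\geq k/2$. So on the boundary of the square $[-\frac12,\frac12]^2$,
\[
|s\tau-t\tau'|\geq\tfrac12\sin\tfrac k2\geq\tfrac k8>10\rho+3\sigma\geq\big|\alpha(s)-\beta(t)-(s\tau-t\tau')\big| .
\]
The map $(s,t)\mapsto\alpha(s)-\beta(t)\in P$ therefore has degree $\pm1$ about the origin, and the two curves meet. As $\Sigma$ is embedded, it has a single normal line at the meeting point. This gives $d(e,e')<6\sigma<k/2$, a contradiction.

\emph{Step 2: Conclusion.} Choose unit vectors $e_1,\dots,e_N$, with $N=N(n,k)$, such that the sets $U_{e_i}$ cover $\Sigma\cap B_\rho$. Let $e$ be a heavy direction if there is one, and any unit vector otherwise. A point of $\Sigma\cap B_\rho$ where $g_e>k$ lies in some $U_{e_i}$ with $d(e,e_i)>k-\sigma>k/2$. By Step 1, no such $e_i$ is heavy. Hence
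\[
\mu(B_\rho\cap\{g_e>k\})\leq N\delta^{-1}\sigma^{-2}\Ec . \qquad\qed
\]

\subsection{Proofs of Theorem \ref{thm:curv} and Corollary \ref{cor:mink}}
Apply Proposition \ref{prop:slice} with $k=k_0$ and $\theta\equiv1$. If $\eps_2\leq\eps_1$ and $C_1\eps_2\leq\eps_0k_0^n\rho^n$, then \eqref{eq:small} holds after rescaling $B_\rho$ to unit size. By Theorem \ref{thm:sheet}, $\overline\Sigma$ is smooth in $B_{\rho/8}$ with $|A|\leq C/\rho$. This proves Theorem \ref{thm:curv}.

For the corollary, let $s=r/\rho_2\leq\frac14$. If $x\in Z_r$, then Theorem \ref{thm:curv} in $B_s(x)$ shows that $\int_{\Sigma\cap B_s(x)}|A|^2>\eps_2s^{n-2}$. We integrate in $x$ and use \eqref{eq:L2} to get
\[
\eps_2s^{n-2}\mathcal L^{n+1}(Z_r)\leq Cs^{n+1}\int_{\Sigma\cap B_{3/4}}|A|^2\leq Cs^{n+1}\Hc^n(\Sigma). \qquad\qed
\]

\section{Compactness}

We now prove Theorem \ref{thm:main}. By a diagonal argument over countably many charts, we may establish (a)--(c) in $B_1$, with $F_j,F\in\Fc(\Lambda)$.

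\subsection{The limit varifold}
By \eqref{eq:L2}, the measures $\kappa_j=|A_j|^2\Hc^n|_{\Sigma_j}$ are locally bounded, uniformly in $j$. By Lemma \ref{lem:cap}, the first variation of area of $|\Sigma_j|$ is given by the mean curvature vector of $\Sigma_j$, with no contribution from the singular set. So it too is locally bounded, uniformly in $j$.

We recall Allard's compactness theorem \cite[6.4]{All72}: a sequence of integral varifolds with locally uniformly bounded mass and first variation subconverges to an integral varifold. We therefore fix a subsequence along which $|\Sigma_j|\to V$, with $V$ integral, and $\kappa_j\rightharpoonup\kappa$ as Radon measures.

Let $R$ be the open set of points that have a neighbourhood in which, for all large $j$, $\overline\Sigma_j$ is smooth and embedded (or empty) with curvature bounded independently of $j$. Put $S=B_1\setminus R$.

If $\overline B_r(x)\subset B_1$ and $\kappa(\overline B_r(x))<\eps_2r^{n-2}$, then Theorem \ref{thm:curv} applies to $\Sigma_j$ in $B_r(x)$ for all large $j$, and so $x\in R$. Thus $\kappa(\overline B_r(x))\geq\eps_2r^{n-2}$ for every $x\in S$ and all small $r$. By Vitali's covering lemma, $S$ has locally finite $\Hc^{n-2}$-measure. As $V$ is integral, $\|V\|(S)=0$.

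Near each point of $R$, the hypersurface $\overline\Sigma_j$ is a union of disjoint graphs of uniform size. Their number is bounded because the area is, and elliptic regularity bounds all their derivatives. Any subsequence of them therefore subconverges smoothly. Two limit graphs that meet are tangent and ordered. Since $F$ is even they solve the same equation, and so they coincide by the strong maximum principle.

It follows that $\Sigma:=R\cap\spt\|V\|$ is a smooth embedded $F$-minimal hypersurface, that $V=\theta|\Sigma|$ with $\theta$ locally constant, and that $\overline\Sigma_j\to\Sigma$ smoothly on $R$ with multiplicity $\theta$. Moreover the measure
\[
\kappa_\Sigma=\theta|A|^2\Hc^n|_\Sigma
\]
satisfies $\kappa_\Sigma\leq\kappa$, so it is locally finite.

If $\|V\|$ vanishes near a point $x$, then the area of $\Sigma_j$ near $x$ tends to zero, and Theorem \ref{thm:sheet} gives $x\in R$. Hence $S\subset\spt\|V\|=\overline\Sigma$, that is, $S=\overline\Sigma\setminus\Sigma$. This proves (a) and (b).

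\subsection{The singular set is $\Hc^{n-2}$-null}
Unlike $\kappa$, the measure $\kappa_\Sigma$ gives no mass to $S$. By the density theorem \cite[Theorem 3.5]{Sim}, for $\Hc^{n-2}$-almost every $x\in S$ we have
\begin{equation}\label{eq:dens}
\lim_{r\to0}r^{2-n}\kappa_\Sigma(B_r(x))=0 .
\end{equation}
(For $n=2$ this plainly holds at every $x\in S$.) It suffices to show that \eqref{eq:dens} implies $x\in R$.

Apply Proposition \ref{prop:slice} with $k=k_0/2$ to the pair $(\Sigma,\theta)$ in $B_r(x)$. This is possible for small $r$, because $\Hc^{n-1}(S)=0$ and \eqref{eq:dens} holds. We obtain a unit vector $e$, depending on $r$, such that
\[
\|V\|\big(B_{\rho r}(x)\cap\{g_e>k_0/2\}\big)\leq C_1r^2\kappa_\Sigma(B_r(x)).
\]
Put $s=\rho r/2$. By \eqref{eq:dens}, we can fix $r$ so small that the right-hand side is less than $\eps_0k_0^ns^n$.

The set of pairs (point, plane) for which the point lies in $\overline B_s(x)$ and the plane has tilt $g_e\geq k_0$ is compact. So varifold convergence gives
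\[
\limsup_{j\to\infty}\Hc^n\big(\Sigma_j\cap B_s(x)\cap\{g_e>k_0\}\big)<\eps_0k_0^ns^n .
\]
Theorem \ref{thm:sheet} now applies to $\Sigma_j$ in $B_s(x)$ for all large $j$. Hence $x\in R$, and (c) is proved.

\subsection{Stability of the limit}
We return to $M$. Conditions (i) and (ii) of Definition \ref{def:class} have been checked for $\Sigma$. For (iii), it suffices to consider $f\in C_c^{0,1}(\Sigma)$ supported in a single component, on which $\theta$ equals a constant $m$. Extend $f$ to a thin tubular neighbourhood of that component, constant along normal geodesics. By (b), for large $j$ this extension restricts to a function $f_j\in C^{0,1}_c(\overline\Sigma_j)$ supported where $\overline\Sigma_j$ is smooth. Lemma \ref{lem:cap} removes any points of $\overline\Sigma_j\setminus\Sigma_j$ in that region, so $Q_{\overline\Sigma_j}(f_j)\geq0$. By smooth convergence, $Q_{\overline\Sigma_j}(f_j)\to m\,Q_\Sigma(f)$. Thus $\Sigma\in\Cc(F)$, and Theorem \ref{thm:main} is proved. \qed

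\subsection{Proof of Corollary \ref{cor:index}}
A hypersurface of index at most $I$ cannot be unstable in $I+1$ disjoint open sets. By the standard argument (see \cite{Sha}), we can therefore pass to a subsequence and find a set $Y$ of at most $I$ points with the following property: each point of $M\setminus Y$ lies in a small ball in which $\Sigma_j$ is stable for all large $j$. A properly embedded hypersurface in a ball is two-sided, so $\Sigma_j\in\Cc(F)$ in that ball. Now apply Theorem \ref{thm:main} in countably many such balls and take a diagonal subsequence. \qed

\appendix
\section{Capacity}\label{app}

\begin{proof}[Proof of Lemma \ref{lem:cap}]
Let $\varphi\in C^\infty_c(B_1)$ satisfy $0\leq\varphi\leq1$, with $\varphi=1$ near $K$. Take a finite partition of unity on $\mathbb S^n$ by smooth even functions $\beta_l\geq0$, each supported in a set of the form $\{g_{e_l}<\frac12\}$. Then $\varphi=\sum_l\varphi\beta_l(\nu)$ on $\Sigma$. So it suffices to approximate each $f=\varphi\beta_l(\nu)$ in $W^{1,2}(\Sigma)$ by functions in $C^{0,1}_c(\Sigma)$ that lie between $0$ and $f$. The sums of these approximations, along a subsequence, are the required $\chi_i$. Note that $|\nabla f|\leq C(1+|A|)$, so $f\in W^{1,2}(\Sigma)$. In this proof $C$ may depend on $\varphi$.

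Let $\pi$ be the projection onto $e_l^\perp\cong\R^n$. Near $\spt f$ it is a local diffeomorphism with locally bi-Lipschitz constant at most $2$. The set $K_0=\pi(S\cap\spt\varphi)$ is compact and has finite $\Hc^{n-2}$-measure. Such a set has zero $2$-capacity in $\R^n$; see \cite[Section 4.7]{EG} for $n\geq3$, and use logarithmic cutoffs for $n=2$. So there are Lipschitz functions $\zeta_i:\R^n\to[0,1]$, vanishing near $K_0$, with $\zeta_i\to1$ a.e.\ and $\int|D\zeta_i|^2\to0$.

For $y\notin K_0$, the fibre $\pi^{-1}(y)\cap\spt f$ is a compact discrete subset of $\Sigma$, so it is finite. Define
\[
w(y)=\Big(\sum_{x\in\Sigma\cap\pi^{-1}(y)}f(x)^2\Big)^{1/2}.
\]
Locally in $\R^n\setminus K_0$, the function $w$ is the Euclidean norm of a finite vector of smooth functions. So it is locally Lipschitz there, and $|Dw(y)|^2\leq C\sum_x|\nabla f(x)|^2$. The area formula gives
\begin{equation}\label{eq:w}
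\int_{\R^n\setminus K_0}|Dw|^2\leq C\int_\Sigma|\nabla f|^2<\infty,\qquad
\int_\Sigma f^2|\nabla(h\circ\pi)|^2\leq C\int_{\R^n}w^2|Dh|^2,
\end{equation}
where the second inequality holds for every locally Lipschitz $h$.

Let $\eta(t)=\min\{1,(2-t)_+\}$. For an integer $m\geq1$ put $h_m=\zeta_{i(m)}\,\eta(w/m)$, where $i(m)\geq m$ is so large that $m^2\int|D\zeta_{i(m)}|^2\leq1/m$. The function $h_m$ is locally Lipschitz on $\R^n$, and it vanishes near $K_0$ and on $\{w\geq2m\}$. Therefore
\[
\int_{\R^n}w^2|Dh_m|^2\leq8m^2\int_{\R^n}|D\zeta_{i(m)}|^2+8\int_{\{w>m\}}|Dw|^2,
\]
which tends to zero as $m\to\infty$ by the first inequality in \eqref{eq:w}.

The product $f\cdot(h_m\circ\pi)$ belongs to $C^{0,1}_c(\Sigma)$ and lies between $0$ and $f$. Also $h_m\circ\pi\to1$ a.e.\ on $\spt f$. By dominated convergence and the second inequality in \eqref{eq:w}, $f\cdot(h_m\circ\pi)\to f$ in $W^{1,2}(\Sigma)$.
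\end{proof}

\end{document}
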